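# Bernoullicity and exponential mixing from non-uniform specification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Climenhaga and Thompson showed that equilibrium states are unique when the obstructions to specification and expansivity carry less than full pressure. We prove that such hypotheses, on an arbitrary compact metric space, also imply the Bernoulli property up to a finite period. Suppose moreover that the period is one, the good orbit segments are hyperbolic, and the potential is Hölder. Then we obtain exponential decay of correlations, the central limit theorem, and analyticity of the pressure. No Markov structure is used, and the results apply to systems without periodic points. In particular, the measure of maximal entropy of a power-free shift with exponent greater than 12 is Bernoulli, which answers a question of Climenhaga.

## 1. Introduction

### Previous results

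Bowen [Bo] proved uniqueness of equilibrium states for expansive homeomorphisms with specification. Climenhaga and Thompson [CT14, CT16] replaced both hypotheses by pressure gaps, and Pacifico, Yang and Yang [PYY] weakened them further.

To our knowledge, the strongest mixing property previously proved in this generality is the K-property. It is due to Ledrappier [Le] in Bowen's setting, to Call and Thompson [CaT] and Call [Ca] for special decompositions, and to Wang [Wa] in the general Climenhaga–Thompson framework.

Stronger conclusions have required symbolic or smooth structure. For subshifts whose good words satisfy additional overlap conditions, Climenhaga [Cl18] built a tower. He deduced the Bernoulli property, exponential mixing, the central limit theorem and analyticity, and he expected a non-symbolic generalization. Buzzi, Crovisier and Sarig [BCS] obtain such properties for strongly positively recurrent diffeomorphisms. Austin [Au] relates Bernoullicity on subshifts to differentiability of the pressure.

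### Hypotheses

Let $f$ be a homeomorphism of a compact metric space $(X,\varrho)$ of diameter at most 1. Let $\varphi$ be continuous, with pressure $P(\varphi)$. Bowen balls are measured with a continuous pseudometric $d$. Usually $d=\varrho$, but the extra freedom is convenient for subshifts and non-invertible maps (§9). For an interval $I\subset\mathbb Z$ put
$$d_I(x,y)=\sup_{i\in I}d(f^ix,f^iy),\qquad S_I\varphi=\sum_{i\in I}\varphi\circ f^i.$$
We write $d_n$ and $S_n$ when $I=[0,n)$.

A *decomposition* consists of sets $\mathcal P,\mathcal G,\mathcal S\subset X\times\mathbb N_0$, each containing $X\times\{0\}$, and for each $(x,n)$ a splitting $n=p+m+s$ with
$$(x,p)\in\mathcal P,\qquad (f^px,m)\in\mathcal G,\qquad (f^{p+m}x,s)\in\mathcal S.$$
Fix scales $0<\delta<\varepsilon$.

**(C1) Specification.** There is $\tau$ such that any nonempty segments $(x_1,n_1),\dots,(x_k,n_k)\in\mathcal G$ can be *glued*. That is, there are $z\in X$ and gaps $g_i\in\{0,\dots,\tau\}$ with $d_{n_i}(f^{t_i}z,x_i)\le\delta$, where $t_1=0$ and $t_{i+1}=t_i+n_i+g_i$. We require this only when $k=4$ or all the $n_i$ are equal.

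**(C2) Bowen property.** There is $V$ such that $|S_n\varphi(x)-S_n\varphi(y)|\le V$ whenever $(x,n)\in\mathcal G$ and $d_n(x,y)\le\varepsilon$.

**(C3) Pressure gap.** We have $\limsup_n\frac1n\log\sup_E\sum_{x\in E}e^{S_n\varphi(x)}<P(\varphi)$, where $E$ ranges over the $(d_n,3\delta)$-separated subsets of $\{x:(x,n)\in\mathcal P\cup\mathcal S\}$.

**(C4) Expansivity gap.** There is $P'<P(\varphi)$ such that every ergodic $m$ with $h(m)+\int\varphi\,dm>P'$ is *almost expansive*: for $m$-a.e. $x$, $d_{\mathbb Z}(x,y)\le\varepsilon$ implies $y=x$.

These conditions do not involve $\varrho$. To obtain rates for Hölder functions we must link $\varrho$ to the dynamics.

**(H) Hyperbolicity on $\mathcal G$.** There are $C$ and $\theta\in(0,1)$ such that $(x,n)\in\mathcal G$ and $d_n(x,y)\le\varepsilon$ imply $\varrho(f^jx,f^jy)\le C\theta^{\min(j,n-j)}$ for $0\le j<n$.

If $f$ is expansive, (H) holds automatically for small $\varepsilon$ when $\varrho$ is Fathi's hyperbolic metric [Fa]. In non-expansive applications such as [CFT], an estimate of this kind is how (C2) is verified.

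### New results

**Theorem A.** *Assume (C1)–(C4) with $\varepsilon\ge7\delta$. Then every ergodic equilibrium state is isomorphic to the product of a Bernoulli shift and a cyclic permutation of $q<\infty$ points.*

*If $\varepsilon\ge100\delta$, there is exactly one equilibrium state $\mu$. In that case $q=1$ if, for two consecutive values of $g$, any four good segments can be glued with all gaps equal to $g$.*

**Theorem B.** *Assume (C1)–(C4) and (H), with $\varepsilon\ge100\delta$. Suppose that $\varphi$ is $\alpha$-Hölder and $q=1$. There are $C$, $t_0>0$ and $\kappa<1$ such that the following hold for all real $a,b,\psi$ of $\alpha$-Hölder norm at most 1.*

1. *$\left|\int a\cdot b\circ f^n\,d\mu-\int a\,d\mu\int b\,d\mu\right|\le C\kappa^n$.*
2. *There are holomorphic functions $p,c$ on $\{|t|<t_0\}$ such that, uniformly in $t$,*
$$\int e^{tS_n\psi}\,d\mu=e^{np(t)+c(t)+O(\kappa^n)}.$$
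*For real $t$ we have $p(t)=P(\varphi+t\psi)-P(\varphi)$. In particular, the pressure is analytic near $t=0$.*
3. *The sums $n^{-1/2}(S_n\psi-n\int\psi\,d\mu)$ converge in law to a centered Gaussian of variance $p''(0)$. If $p''(0)>0$, the distribution functions converge uniformly at rate $O(n^{-1/2})$.*
4. *Every invariant probability measure $m$ satisfies*
$$\Big|\int\psi\,dm-\int\psi\,d\mu\Big|^2\le C\Big(P(\varphi)-h(m)-\int\varphi\,dm\Big).$$

**Theorem C.** *The unique equilibrium state of a flow satisfying the hypotheses of [CT16, Theorem A] is Bernoulli if it is weakly mixing.*

**Corollary D.**

1. *Under the hypotheses of [CT14, Theorem B], the natural extension of the measure of maximal entropy is Bernoulli. For nontrivial positively expansive factors of $\beta$-shifts, the conclusions of Theorem B also hold, in an expanding metric.*
2. *For an expansive homeomorphism with specification, the equilibrium state of every Bowen potential is Bernoulli. The conclusions of Theorem B hold for potentials that are Hölder in a hyperbolic metric.*
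3. *For $\beta>12$, the measure of maximal entropy of the $\beta$-power-free shift on at least two letters is Bernoulli and satisfies the conclusions of Theorem B.*
4. *The same holds for the equilibrium state of a Hölder potential on a coded shift, if the lengths of the generators have gcd 1 and the subwords of generators carry less than full pressure.*

Part 3 answers the question in [Cl25, Remark 1.3]. These shifts have no periodic points, so the Markov coding of [Cl18] cannot exist for them. Part 4 answers [Cl18, Question 1.9] in the aperiodic case.

### Method

Theorem A comes from an abstract criterion (§3): weak mixing, together with bounded mutual information between the coarse past and the coarse future, implies the Bernoulli property.

For Theorem B we show that, outside an exponentially small set, orbit segments with a long overlap can be spliced exactly (§7). We then take two independent orbits and exchange their futures at many times (§8). These exchanges cancel the covariance, much as path switching does in the Karlin–McGregor formula.

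Below, $C$ and $c$ denote positive constants that may change from line to line.

## 2. Capacity

Rescale $d$ so that $\delta=1$. A partition of $d_I$-diameter at most $\varepsilon$ is a generator for $f^{|I|}$ with respect to any almost expansive measure. Hence $P(\varphi)$ is finite, and we normalize $P(\varphi)=0$. By ergodic decomposition, every equilibrium state is almost expansive.

Call $[i,i+n)$ an *obstruction* for $x$ if $(f^ix,n)\in\mathcal P\cup\mathcal S$. For each $x$, the decomposition splits each finite interval into a *prefix*, a *core* and a *suffix*.

The *weight* of a set $A$ is $w_I(A)=\sup_Ae^{S_I\varphi}$. Let $\Lambda_I(E,r)$ be the supremum of $\sum_{x\in E'}e^{S_I\varphi(x)}$ over $E'\subset E$ whose points have mutual $d_I$-distance at least $r$. Let $\operatorname{cap}_I(E,r)$ be the infimum of $\sum_Aw_I(A)$ over finite covers of $E$ by sets of $d_I$-diameter less than $r$. The covers may be taken open.

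Capacity is subadditive in $E$ and nonincreasing in $r$. For adjacent intervals,
$$\operatorname{cap}_{I\cup J}(E\cap E',r)\le\operatorname{cap}_I(E,r)\operatorname{cap}_J(E',r).$$
We use this without further comment. Also,
$$\Lambda_I(E,r)\le\operatorname{cap}_I(E,r),\qquad\operatorname{cap}_I(E,2r+1)\le2\Lambda_I(E,r).\tag{2.1}$$
For the second inequality, repeatedly choose a remaining point of $E$ whose weight is at least half the remaining supremum, and remove its open $r$-ball. We call the chosen points a *greedy $r$-separated set*. Every point of $E$ is at distance less than $r$ from a chosen point of at least half its weight.

**Lemma 2.1.** *There are $C,\gamma_0>0$ such that for all finite $I$,*
$$\operatorname{cap}_I(\{x:I\text{ is an obstruction for }x\},7)\le Ce^{-\gamma_0|I|},\qquad\operatorname{cap}_I(X,7)\le C.$$

*Proof.* The first bound follows from (C3) and (2.1).

Take a 3-separated family of good segments of length $n$ and total weight $W$, and glue each $k$-tuple. Some gap vector is shared by tuples of total weight at least $W^k(\tau+1)^{-k}$. Their gluing points are 1-separated on $[0,k(n+\tau))$. Each has at least $e^{-k(V+\tau\|\varphi\|_\infty)}$ times the weight of its tuple. Since $P(\varphi)=0$, letting $k\to\infty$ gives $W\le C$.

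So the good segments of each length have bounded capacity at scale 7. Summing over prefix and suffix lengths gives $\operatorname{cap}_I(X,7)\le C\sum_{p,s}e^{-\gamma_0(p+s)}$. ∎

**Lemma 2.2.** *We have $\operatorname{cap}_I(X,\varepsilon)\ge1$. If $m$ is an equilibrium state, then:*

*(a) there are partitions $\mathcal A_n$ of $d_n$-diameter less than 7 with $H_m(\mathcal A_n)\le nh(m)+C$;*

*(b) $\inf_I\operatorname{cap}_I(E,\varepsilon)>0$ whenever $m(E)>0$.*

*Proof.* If $m$ is almost expansive and $\mathcal A$ has $d_I$-diameter at most $\varepsilon$, then
$$|I|\Big(h(m)+\int\varphi\,dm\Big)\le H_m(\mathcal A)+\int S_I\varphi\,dm\le\sum_{A\in\mathcal A}m(A)\log\frac{w_I(A)}{m(A)}\le\log\sum_{A\in\mathcal A}w_I(A).$$
Together with (C4) and the variational principle, this gives the first claim. Together with Lemma 2.1, it gives (a).

For (b), partition $E$ and $X\setminus E$ separately, and apply Jensen's inequality to each part of the middle sum. This gives
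$$0\le\log2+m(E)\log\operatorname{cap}_I(E,\varepsilon)+(1-m(E))\log C.\qquad∎$$

Write $\bar\varrho_I(x,y)=|I|^{-1}\sum_{i\in I}\varrho(f^ix,f^iy)$ and $\bar\varrho_n=\bar\varrho_{[0,n)}$.

**Lemma 2.3.** *Let $m$ be almost expansive. An $f\times f$-invariant measure with first marginal $m$ that is carried by $\{d\le\varepsilon\}$ is carried by the diagonal. Consequently, if $x$ is forward generic for $m$ and $d_{[0,\infty)}(x,z)\le\varepsilon$, then $\bar\varrho_n(x,z)\to0$. The same holds in backward time.*

*Proof.* By invariance, such a measure is carried by $\{d_{\mathbb Z}\le\varepsilon\}$. For the consequence, apply this to the limits of the empirical measures of $(x,z)$. ∎

## 3. A criterion for the Bernoulli property

A mixing finite-valued process with finite mutual information between past and future is weak Bernoulli; see [Br]. We need a version in which the observed partition changes with the time horizon and need not come from a fixed generator.

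**Theorem 3.1.** *Let $\mu$ be a weakly mixing measure for a homeomorphism $f$ of $X$. Suppose that for each $\eta>0$ there are $\varepsilon>0$ and $C$ such that:*

*(a) every $f\times f$-invariant probability measure with first marginal $\mu$ that is carried by $\{d\le\varepsilon\}$ has $\int\varrho\le\eta$;*

*(b) for every $n$ there is a finite Borel partition $\mathcal A_n$ of $d_n$-diameter at most $\varepsilon$ with $H_\mu(\mathcal A_n)\le h_\mu(f^n,\mathcal A_n)+C$.*

*Then $(f,\mu)$ is Bernoulli.*

*Proof.* Fix $\eta$. Averaging along orbits and taking weak limits, (a) shows that
$$z\sim\mu\ \text{ and }\ d_n(z,x)\le\varepsilon\ \text{ a.s.}\quad\Longrightarrow\quad\mathbb E\,\bar\varrho_n(z,x)\le\eta+o(1),\tag{3.1}$$
uniformly over such random pairs as $n\to\infty$.

*Step 1: resampling.* Let $z\sim\mu$, and let $A_i\in\mathcal A_n$ be the atom containing $f^{in}z$. Given $z$, choose points $z_i$ independently with laws $\mu(\cdot\mid A_i)$. Then each $z_i$ has law $\mu$, and the mutual information satisfies
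$$I(z_i;z_{i-1},\dots,z_{i-r})=H(A_i)-H(A_i\mid A_{i-1},\dots,A_{i-r})\le C.\tag{3.2}$$

Let $(x,y,z)$ be a subsequential limit in law of $(f^nz_{-1},z_0,z)$. By lower semicontinuity of relative entropy,
$$z\sim\mu,\qquad\operatorname{law}(x,y)\ll\mu\times\mu,\qquad d_{(-\infty,0)}(x,z)\le\varepsilon,\qquad d_{[0,\infty)}(y,z)\le\varepsilon.\tag{3.3}$$

*Step 2: concentration.* Let $v_n\le1$ be the supremum of the standard deviations under $\mu$ of functions that are 1-Lipschitz for $\bar\varrho_n$. We claim that $v_n\to0$.

Apply $f^j$ to all three points in (3.3), with $j$ independent and uniform in $[0,J)$. Since $\mu\times\mu$ is ergodic, the law of $(x,y)$ tends to $\mu\times\mu$ in total variation as $J\to\infty$. Fix $J$ large, and change $(x,y)$ on an event of probability at most $\eta$ so that its law is exactly $\mu\times\mu$. By (3.1), both $\mathbb E\bar\varrho_{[-n,0)}(x,z)$ and $\mathbb E\bar\varrho_n(y,z)$ are at most $2\eta+o(1)$.

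Write $N=n+n'$ with $|n-n'|\le1$. Let $G$ be 1-Lipschitz for $\bar\varrho_{[-n,n')}$, and set
$$\tilde G(x,y)=\inf_w\Big\{G(w)+\tfrac nN\bar\varrho_{[-n,0)}(x,w)+\tfrac{n'}N\bar\varrho_{n'}(y,w)\Big\}.$$
Then $\tilde G(z,z)=G(z)$. Hence $|\tilde G(x,y)-G(z)|$ is at most 1 and has mean at most $2\eta+o(1)$. Since $x$ and $y$ are independent, the Efron–Stein inequality gives
$$\operatorname{Var}\tilde G(x,y)\le(n/N)^2v_n^2+(n'/N)^2v_{n'}^2.$$
So $v=\limsup v_n$ satisfies $v\le v/\sqrt2+\sqrt{2\eta}$. As $\eta$ is arbitrary, $v=0$.

*Step 3: coupling.* Let $\rho$ be a probability measure with relative entropy $D$ with respect to $\mu$, and let $B>1$. By Kantorovich duality, the $\bar\varrho_n$-transport distance from $\rho$ to $\mu$ is at most
$$Bv_n+\rho\{d\rho/d\mu>B\}\le Bv_n+\frac{D+1}{\log B}.$$
Apply this successively to the law of $z_i$ given $z_0,\dots,z_{i-1}$, as in Marton's coupling method. By (3.2), we obtain independent points $y_i\sim\mu$ with
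$$\mathbb E\bar\varrho_n(z_i,y_i)\le Bv_n+(C+1)/\log B.$$
Choose $B$ large and use (3.1). For all large $n$ and all $i\ge0$ we get $\mathbb E\bar\varrho_n(f^{in}z,y_i)\le2\eta$.

Let $\mathcal B$ be a finite partition with $\mu$-null boundary. It follows that the $\bar d$-distance between the $\mathcal B$-process and the concatenation of independent copies of its $n$-block tends to 0. This property is almost block independence, and it implies that the process is Bernoulli [Sh, §IV.1]. A refining sequence of such partitions generates the Borel sets. An increasing limit of Bernoulli factors is Bernoulli [Or], so $\mu$ is Bernoulli. ∎

**Proof of the first assertion of Theorem A.** Let $\mu$ be an ergodic equilibrium state. Lemmas 2.3 and 2.2 give conditions (a) and (b), with our fixed $\varepsilon$ for every $\eta$. Step 1 did not use weak mixing, so (3.3) holds.

Let $\chi$ be an eigenfunction. The quantity $|\chi(f^jy)-\chi(f^jz)|$ does not depend on $j$. By Lemma 2.3 and the ergodic theorem, its Cesàro limit is at most $2\|\chi-\chi'\|_1$ for every continuous $\chi'$. Hence $\chi(y)=\chi(z)$ almost surely, and likewise $\chi(x)=\chi(z)$.

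So two independent points have the same image in the Kronecker factor with positive probability. That factor therefore has an atom, and it is a cyclic permutation of $q<\infty$ points.

The corresponding components $\mu_i=f^i_*\mu_0$, $i\in\mathbb Z/q$, are weakly mixing for $f^q$. Each $H_{\mu_i}(\mathcal A_{qn})$ is at least $qnh(\mu)$. By concavity, their average is at most $qnh(\mu)+C$. Thus $H_{\mu_0}(\mathcal A_{qn})\le qnh(\mu)+qC$, and Theorem 3.1 applies to $(f^q,\mu_0)$ with the pseudometric $d_q$.

Therefore $(f,\mu)$ is a tower of constant height $q$ over a Bernoulli shift. Bernoulli shifts have Bernoulli $q$-th roots, so this tower is the required product. ∎

**Proof of Theorem C.** We use two facts from [CT16]. First, at arbitrarily small scales, the time-$t$ partition sums over separated sets are at most $Ce^{tP}$, with $C$ depending on the scale (§4 there). Second, partitions of small diameter in the time-$t$ Bowen metric carry the full entropy of the time-$t$ map (Proposition 3.4 there).

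Let $f$ be the time-one map and $d\ge\varrho$ the time-one Bowen metric. By (2.1) and the Jensen inequality in Lemma 2.2, these facts give condition (b) of Theorem 3.1 for arbitrarily small $\varepsilon$. Condition (a) is trivial when $\varepsilon\le\eta$. The time-one map of a weakly mixing flow is weakly mixing, so it is Bernoulli. ∎

## 4. Gibbs bounds and uniqueness

From now on $\varepsilon\ge100$. The counting arguments here follow [Bo, CT14]. We include them because our hypotheses differ slightly from the published ones.

**Lemma 4.1.** *Let $E=X$, or let $E$ have positive measure for some equilibrium state. There are $M,c$ such that each interval $I$ has a subinterval $I'$, missing at most $M$ points at each end, with*
$$\Lambda_{I'}(\{x\in E:\text{the core of }I\text{ for }x\text{ is }I'\},17)\ge c.$$

*Proof.* Let $E_{p,s}$ be the part of $E$ with prefix length $p$ and suffix length $s$, and let $I'$ be the corresponding core. Then
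$$\operatorname{cap}_I(E_{p,s},35)\le Ce^{-\gamma_0(p+s)}\operatorname{cap}_{I'}(E_{p,s},35).$$
The last factor is bounded above. The sum of the left sides is bounded below, by Lemma 2.2. So the last factor is bounded below for some bounded $p,s$. Now apply (2.1). ∎

**Lemma 4.2.** *There are an equilibrium state $\mu$ and $c>0$ such that, for all nonempty $(x,n),(y,n')\in\mathcal G$,*
$$\sum_{g=0}^\tau\mu\{z:d_n(z,x)\le8,\ d_{n'}(f^{n+g}z,y)\le8\}\ge ce^{S_n\varphi(x)+S_{n'}\varphi(y)}.$$
*If any four good segments can be glued with all gaps equal to $g$, the single term $g$ suffices. Fixing $(y,n')$ gives*
$$\mu\{z:d_n(z,x)\le8\}\ge ce^{S_n\varphi(x)}\qquad\text{for }(x,n)\in\mathcal G.\tag{4.1}$$

*Proof.* Let $E_N$ be a greedy 7-separated subset of $X$ for $d_N$. Its total weight lies in $[1/2,C]$, by Lemmas 2.1 and 2.2. Let $m_N$ be the probability measure on $E_N$ proportional to weight. Let $\mu$ be a limit point of $N^{-1}\sum_{t<N}f^t_*m_N$. By Misiurewicz's argument [Wal, proof of Theorem 9.10], $\mu$ is an equilibrium state.

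Let $O$ be the union of the closed sets in the statement. For $\ell\in[N/3,2N/3]$, apply Lemma 4.1 with $E=X$ to the lengths $\ell$ and $N-\ell-n-n'-3\tau$. This gives two 17-separated families of good segments. Glue a member of the first family, then $x$, then $y$, then a member of the second. Keep the gap vector that carries the most weight.

The resulting points are 15-separated for $d_N$, and their total weight is at least $ce^{S_n\varphi(x)+S_{n'}\varphi(y)}$. Their representatives in $E_N$ are distinct and lie in $f^{-t}O$, for a single $t$ at bounded distance from $\ell$. Sum over $\ell$ and pass to the limit. ∎

**Lemma 4.3.** *Let $E^-,E^+$ be compact sets, each of positive measure for some equilibrium state. There are $a,b\ge0$ and $g\le\tau$ such that*
$$\{z:\exists x\in E^-,\ y\in E^+\text{ with }d_{(-\infty,0)}(z,f^{-a}x)\le8,\ d_{[0,\infty)}(f^gz,f^by)\le8\}$$
*has positive $\mu$-measure. The number $a$ depends only on $E^-$, and $[-a,0)$ is an obstruction for some point of $E^-$. The same holds for $b$, $[0,b)$ and $E^+$. The gap $g$ can be prescribed as in Lemma 4.2.*

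*Proof.* Apply Lemma 4.1 to $E^-$ on $[-n,0)$, along a sequence $n\to\infty$ for which the suffix length $a$ is constant. Do the same for $E^+$ on $[0,n')$, with constant prefix length $b$.

Sum Lemma 4.2 over the two separated families. For fixed $g$ the sets involved are disjoint. So the finite-time versions of the displayed set, summed over $g$, have measure bounded below. They are compact and decrease to the displayed set. ∎

**End of the proof of Theorem A.** We use Hopf's argument. Let $m^\pm$ be ergodic equilibrium states, and let $E^\pm$ be compact sets of positive measure consisting of points generic for $m^\pm$ in both time directions. By Lemmas 4.3 and 2.3, a set of positive $\mu$-measure is backward generic for $m^-$ and forward generic for $m^+$. Forward and backward averages agree almost everywhere, so $m^-=m^+$. This proves uniqueness.

Now take $E^-$ generic for $(f^q,\mu_i)$ and $E^+$ generic for $(f^q,\mu_j)$. The same argument gives
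$$i-a\equiv j+b-g\pmod q.\tag{4.2}$$
If two consecutive values of $g$ can be prescribed, then $q=1$. ∎

We also have the upper Gibbs bound
$$\mu(E)\le C\operatorname{cap}_I(E,40)\qquad\text{for Borel }E.\tag{4.3}$$
To see this, repeat the construction of $m_N$ with greedy 40-separated sets. Their total weight is at least $1/2$ because $\varepsilon\ge81$. By uniqueness, the limit is again $\mu$. Let $A$ be open with $d_I$-diameter less than 40. Whenever $I+t\subset[0,N)$,
$$m_N(f^{-t}A)\le2\operatorname{cap}_{[0,N)}(f^{-t}A,40)\le Cw_I(A).$$
Thus $\mu(A)\le Cw_I(A)$, and (4.3) follows.

## 5. Large deviations for two orbits

In §§5–8 we assume the hypotheses of Theorem B. By Theorem A, $\mu$ is Bernoulli. Put
$$h=h(\mu)=-\int\varphi\,d\mu,\qquad\nu=\mu\times\mu,\qquad F=f\times f,\qquad\Phi(x,y)=\varphi(x)+\varphi(y).$$
Define capacity on $X^2$ using $\Phi$ and the maximum pseudometric. Then
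$$\nu(E)\le C|I|\operatorname{cap}_I(E,40).\tag{5.1}$$
Indeed, cut a member $A$ of a cover into $O(|I|)$ pieces according to the integer part of $S_I\varphi(x)$. The weights of the two projections of a piece have product at most $e\,w_I(A)$. Now apply (4.3).

The next two lemmas also apply to single orbits, by taking sets of the form $E\times X$.

**Lemma 5.1.** *Let $T=F^L$ with $L\ge1$, let $\nu(\partial U)=0$, and let $\eta>0$. The set*
$$E_n=\Big\{\Big|\frac1n\sum_{j<n}1_U\circ T^j-\nu(U)\Big|>\eta\Big\}$$
*has $\nu$-measure exponentially small in $n$.*

*Proof.* We first show, following Berg and Ledrappier [Le], that $\nu$ is the only equilibrium state of $(T,S_L\Phi)$. Let $m$ be one. Its marginals are equilibrium states for $f^L$, so they equal $\mu$ by uniqueness and total ergodicity. Its entropy is the sum of theirs.

Additivity of entropy passes to factors. So for finite partitions $\mathcal A,\mathcal B$ of $X$,
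$$H_m(\mathcal A\times\mathcal B)\ge h_m(T^k,\mathcal A\times\mathcal B)=h_\mu(f^{kL},\mathcal A)+h_\mu(f^{kL},\mathcal B).$$
By the K-property, the right side tends to $H_\mu(\mathcal A)+H_\mu(\mathcal B)$ as $k\to\infty$. Hence $m=\nu$.

Suppose the lemma fails. By (5.1) and (2.1), along a subsequence there are separated subsets of $E_n$ of total weight at least $e^{-o(n)}$, on which the deviation has a fixed sign. Misiurewicz's construction then produces averaged measures that converge to an equilibrium state, hence to $\nu$. But their values on $U$ stay at least $\eta$ away from $\nu(U)$, a contradiction. ∎

**Lemma 5.2.** *Given $\gamma,\eta>0$, there is $N_0$ with the following property. Suppose that Borel sets $Q_I\subset X^2$, indexed by intervals with $|I|\ge N_0$, satisfy $\operatorname{cap}_I(Q_I,40)\le e^{-\gamma|I|}$. Call a time $t$ covered for $p\in X^2$ if $p\in Q_{[i,j)}$ for some $i\le t\le j$. Then the probability that more than $\eta n$ times in $[0,n)$ are covered is exponentially small in $n$.*

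*Proof.* Intervals longer than $n$ contribute at most $C\sum_{\ell>n}\ell^2e^{-\gamma\ell}$. The other relevant intervals lie in $[-n,2n)$. If they cover $\eta n$ times, Vitali's lemma gives a disjoint subfamily of total length at least $\eta n/6$.

Such a family has at most $3n/N_0$ members. For each family, the corresponding event has capacity at most $C^{1+3n/N_0}e^{-\gamma\eta n/6}$ on $[-n,2n)$. The exponential growth rate of the number of families tends to 0 as $N_0\to\infty$. Apply (5.1). ∎

## 6. A partition with thin boundary

Choose $r>0$ so that $\varrho$-balls of radius $2r$ have $d$-diameter at most 1. Cover $X$ by finitely many balls $B(c_i,r)$, and choose radii $r_i$ independently and uniformly in $[r,2r]$. Let $\xi$ be the partition generated by the balls $B(c_i,r_i)$, and put
$$D(x)=\min_i|\varrho(x,c_i)-r_i|.$$
If $\varrho(x,y)<D(x)$, then $x$ and $y$ lie in the same atom. Almost surely $\mu\{D=0\}=0$.

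Write $x_I$ for the $\xi$-itinerary of $x$ on $I$. An *$I$-cylinder* is a level set of $x\mapsto x_I$. A finite word is *admissible* if it is an itinerary. The partition $\xi$ is a generator for $\mu$.

Given $I$ and $k$, let $I^+$ be $I$ enlarged by $3k$ at each end. Let $B(I,k)$ be the set of $x$ that either have an obstruction of length at least $k$ inside $I^+$, or satisfy $D(f^jx)\le\theta^k$ for some $j\in I$.

**Lemma 6.1.** *For almost every choice of radii there are $C,\gamma_1>0$ such that, for all large $k$, all $I$, and every union $E$ of $I$-cylinders,*
$$\operatorname{cap}_{I^+}(B(I,k),7)\le C|I^+|^2e^{-\gamma_1k},\tag{6.1}$$
$$\operatorname{cap}_{I^+}(E,35)\le C|I^+|^2\big(\mu(E)+e^{-\gamma_1k}\big).\tag{6.2}$$

*Proof.* Lemma 2.1 handles the points with a long obstruction.

For the remaining points in (6.1), fix covers of $X$ of bounded total weight by sets of $d_{[-2k,2k]}$-diameter less than 7. Suppose $x$ has no obstruction of length at least $k$ in $[-2k,2k]$. By (H), any member containing $x$ has $\varrho$-diameter $O(\theta^k)$. A set of that diameter meets $\{D\le\theta^k\}$ with probability $O(\theta^k)$. By Markov's inequality and Borel–Cantelli, the members of that diameter which meet $\{D\le\theta^k\}$ almost surely have total weight $O(\theta^{k/2})$. Translating and summing over $j\in I$ gives (6.1).

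Now let $x\in E\setminus B(I,k)$. Its core $I'$ in $I^+$ contains the $2k$-neighborhood of $I$. If $d_{I'}(x,z)\le8$, then (H) gives
$$\varrho(f^jx,f^jz)\le C\theta^{2k}<D(f^jx)\qquad\text{for }j\in I,$$
so $z\in E$. By (4.1), any 17-separated set of such points $x$ with a given core has weight at most $C\mu(E)$. Apply (2.1), sum over the possible cores, and add (6.1). ∎

Fix such radii. Put $W_k=[-203k,203k)$. For large $k$, choose an open set $B_k\supset B([-200k,200k),k)$ with $\mu(\partial B_k)=0$ and with $\operatorname{cap}_{W_k}(B_k,7)$ exponentially small in $k$. This is possible by slightly enlarging a cover. Define the compact sets
$$K_M=X\setminus\bigcup_{k\ge M}B_k.$$
By (4.3), $\mu(K_M)\to1$. We only use large $M$.

Let $x\in K_M$ and $\ell\ge\max(10M,|j|/10)$. Then
$$d_{[j-\ell,j+\ell]}(x,z)\le\varepsilon\quad\Longrightarrow\quad\varrho(f^jx,f^jz)\le\theta^{\ell/2}\ \text{ and }\ x_j=z_j.\tag{6.3}$$
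Indeed, take $k=\lfloor\ell/10\rfloor$. Since $x\notin B_k$, (H) bounds the distance by $C\theta^{\ell-k}\le\theta^{\ell/2}<D(f^jx)$.

In particular, a point of $K_M$ is the only point of $X$ with its itinerary. The itinerary map is a homeomorphism of $K_M$ onto its image.

## 7. Splicing along overlaps

Specification joins orbit segments only after inserting a gap, whose contents we do not control. This section removes the gap.

Fix $M$ with $\mu(K_M)>0$, and put $K^\pm=f^{\pm11M}K_M$. Call a word $w$ on $[0,n)$ a *future word* if $\mu(K^+\cap[w])>0$. Call a word $v$ on $[-n,0)$ a *past word* if $\mu(K^-\cap[v])>0$. We identify words with their translates. Put
$$\pi_m^+(x)=\mu(K^+\mid x_{[0,m)}),\qquad\pi_m^-(x)=\mu(K^-\mid x_{[-m,0)}),$$
with value 0 on null cylinders.

**Lemma 7.1.** *There are words $v,u,w$ and $c>0$ such that:*

*(a) $v'uw'$ is admissible for every past word $v'$ ending in $v$ and every future word $w'$ beginning with $w$;*

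*(b) the following set has positive measure:*
$$R=\{z:z_{[-|v|,|u|+|w|)}=vuw,\ \ \pi_m^-(z)\ge c\text{ and }\pi_m^+(f^{|u|}z)\ge c\text{ for all }m\}.$$

*Proof.* We use Bertrand's minimality argument [Be]. Let $\mathcal C(v,w)$ be the set of words $u$ with $|u|\le22M+\tau$ for which $vuw$ is admissible. Choose a past word $v$ and a future word $w$ that minimize $|\mathcal C(v,w)|$. Extending $v$ to the left or $w$ to the right can only shrink this set. So (a) holds for every $u\in\mathcal C(v,w)$.

By martingale convergence, $\inf_m\pi_m^\pm>0$ almost everywhere on $K^\pm$. Choose $c>0$ and compact sets $E^\pm\subset K_M$ of positive measure with
$$f^{11M}E^+\subset[w]\cap\{\inf_m\pi_m^+\ge c\},\qquad f^{-11M}E^-\subset[v]\cap\{\inf_m\pi_m^-\ge c\}.$$
Apply Lemma 4.3. Since $E^\pm\subset K_M$, we have $a,b<M$. By (6.3), each point of the resulting set has an itinerary of the form
$$x_{(-\infty,-11M)}\;u\;y_{[11M,\infty)},\qquad x\in E^-,\ y\in E^+,\ |u|=22M+g-a-b.$$
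Some $u$ occurs on a set of positive measure. This $u$ belongs to $\mathcal C(v,w)$, and a translate of that set lies in $R$. ∎

Call probability measures $\rho_k$ *mild* for intervals $I_k$ if $|I_k|\to\infty$ and $\rho_k\le e^{o(|I_k|)}\mu$. Events of exponentially small $\mu$-measure then have $\rho_k$-measure tending to 0.

The next lemma says that, under a mild measure, a long word that begins like a future word usually is one. Its proof uses convergence of entropy as well as weak convergence.

**Lemma 7.2.** *Let $\rho_k$ be mild for $I_k=[i_k,j_k)$. Choose $x\sim\rho_k$ and an independent uniform $t\in I_k$. For each $c>0$,*
$$\lim_{m\to\infty}\limsup_{k\to\infty}\mathbb P\big(\pi_m^+(f^tx)\ge c\text{ and }x_{[t,j_k)}\text{ is not a future word}\big)=0.$$
*The symmetric statement holds for past words.*

*Proof.* Write $I=I_k$ and $x'=f^tx$. By Lemma 5.1, the law of $x'$ converges weakly to $\mu$.

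We first show that
$$H(x_I)\ge|I|(h-o(1)).\tag{7.1}$$
Fix $\eta>0$. By Lemma 2.1 and (4.3), with probability tending to 1 the prefix and suffix of $I$ have total length at most $\eta|I|$. For such $x$, (C2) and (4.3) give
$$\log\rho_k[x_I]\le S_I\varphi(x)+2\eta|I|\|\varphi\|_\infty+o(|I|).$$
Since $\mathbb ES_I\varphi/|I|\to-h$ and $\eta$ is arbitrary, (7.1) follows.

Fix $\eta$ again. There is a union $K'$ of $[-s,s)$-cylinders, for some $s$, such that
$$\mu(K^+\triangle K')\le\eta,\qquad\limsup_k\mathbb P(x'\in K^+\triangle K')\le\eta.\tag{7.2}$$
To find it, use Lemma 5.2 to discard all but finitely many of the open sets whose removal defines $K_M$. The resulting set has null boundary, and we approximate it by cylinders.

Let $\mathcal H=\sigma(t,x_{[t,j_k)})$. Telescoping and (7.1) give
$$H(x'_{[-s,0)}\mid\mathcal H)=\frac1{|I|}\sum_{t\in I}\big(H(x_{[t-s,j_k)})-H(x_{[t,j_k)})\big)\ge sh-o(1).$$
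On the other hand, as $k\to\infty$, $H(x'_{[-s,0)}\mid x'_{[0,m)})$ tends to its value under $\mu$. That value decreases to $sh$ as $m\to\infty$.

Outside an event of probability $m/|I|$, the word $x'_{[0,m)}$ is determined by $\mathcal H$. So, given this word, $\mathcal H$ carries asymptotically no further information about $x'_{[-s,0)}$. Pinsker's inequality yields
$$\lim_m\limsup_k\mathbb E\big|\mathbb P(x'\in K'\mid\mathcal H)-\mathbb P(x'\in K'\mid x'_{[0,m)})\big|=0.$$
Together with weak convergence and (7.2), this gives
$$\limsup_m\limsup_k\mathbb E\big|\mathbb P(x'\in K^+\mid\mathcal H)-\pi_m^+(x')\big|\le2\eta.$$

If $x_{[t,j_k)}$ is not a future word, then $\mathbb P(x'\in K^+\mid\mathcal H)=0$, because $\rho_k\ll\mu$. So the iterated upper limit in the lemma is at most $2\eta/c$. Let $\eta\to0$. ∎

**Proposition 7.3.** *There is $\gamma>0$ such that the following holds for large $k$. Let $I=[i,j)$ and $I'=[i',j')$ lie in $[-40k,40k)$, with $i\le i'$, $j\le j'$ and $|I\cap I'|\ge k$. Then there are a union $E$ of $I$-cylinders and a union $E'$ of $I'$-cylinders, each of measure at most $e^{-\gamma k}$, with this property: if $x\notin E$ and $y\notin E'$ have the same itinerary on $I\cap I'$, then the combined word $x_I\cup y_{I'}$ is admissible.*

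*Proof.* Form a bipartite graph on the $I$-words and the $I'$-words. Join two words if they agree on the overlap and their union is inadmissible. Go through the edges in turn, giving each as much mass as possible, subject to the total mass at each word being at most its $\mu$-measure.

Every edge then has a saturated endpoint. Let $E$ and $E'$ consist of the saturated words. Their measures are at most the total mass, so it suffices to show that this mass is exponentially small.

Suppose instead that it is $e^{-o(k)}$ along a sequence. Normalize it, and lift each word to $X$ using $\mu$ conditioned on its cylinder. We obtain random pairs $(x,y)$ with mild marginals which agree on $I\cap I'$ and have $x_I\cup y_{I'}$ inadmissible.

Choose $t$ uniformly in $I\cap I'$, and fix a large $m\ge|v|,|w|$. By Lemma 5.1, with probability at least $\mu(R)-o(1)$, both $f^tx$ and $f^ty$ agree on $[-m,|u|+m)$ with a point of $R$.

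The overlap occupies at least $1/80$ of each interval. So by Lemma 7.2, if $m$ is large enough, then with positive probability $x_{[i,t)}$ is in addition a past word and $y_{[t+|u|,j')}$ is a future word. Lemma 7.1(a) makes $x_I\cup y_{I'}$ admissible, a contradiction. ∎

**Proposition 7.4.** *There are $\gamma>0$ and sets $Q_n\subset X$, with $\operatorname{cap}_{[0,n)}(Q_n,35)\le Ce^{-\gamma n}$, that have the following property. Call the words $x_{[0,n)}$, $x\in Q_n$, bad. Let $L$ be a large multiple of 40, and let $\omega\in\xi^{\mathbb Z}$ satisfy:*

- *$\omega_{[-L,L)}$ is admissible, and so are all finite subwords of $\omega_{(-\infty,0)}$ and of $\omega_{[0,\infty)}$;*
- *no word $\omega_{[i,j)}$ with $i\le0\le j$ and $j-i\ge L$ is bad.*

*Then $\omega$ is the itinerary of a unique point, and that point lies in $K_{L/40}$.*

*Proof.* For each large $k$, apply Proposition 7.3 to the two pairs
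$$[-17k,17k),\ [3k,40k)\qquad\text{and}\qquad[-40k,-3k),\ [-14k,37k).$$
By (6.2), the four exceptional sets have exponentially small capacity on the respective enlarged intervals
$$[-20k,20k),\quad[0,43k),\quad[-43k,0),\quad[-17k,40k).$$
The same holds for $B_k$ on $W_k$. Translate these sets so that their intervals start at 0. Let $Q_n$ be the union of those whose interval has length $n$; there are at most five.

Suppose that $k\ge L/20$ and that $\omega$ is admissible on $[-20k,20k)$. On the first two enlarged intervals, $\omega$ is admissible and not bad. So it avoids the first two exceptional sets, and it is admissible on $[-17k,40k)$.

The same argument for the second pair gives admissibility on $[-40k,37k)$, which contains $[-20(k+1),20(k+1))$. By induction from $k=L/20$, every finite subword of $\omega$ is admissible.

Let $z^n$ realize $\omega_{[-n,n)}$. For fixed $k\ge L/40$ and large $n$ we have $z^n\notin B_k$, since $\omega_{W_k}$ is not bad. So any limit point $z$ lies in $K_{L/40}$. Its orbit avoids $\{D=0\}$, so its itinerary is $\omega$. Uniqueness follows from (6.3). ∎

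## 8. Exchanging futures

### Free sites

Fix $M_1$ with $\mu(R\cap K_{M_1})>0$. We choose first a large $N\ge20M_1$, and then a much larger multiple $L$ of 40, with $L\ge2N$.

Let $R_0\subset R\cap K_{M_1}$ have positive measure and lie in a single $[-N,N)$-cylinder. By Lemma 7.1, the past of any point of $R_0$ followed by the future of any other has all its finite subwords admissible.

The intervals $[jL,(j+1)L)$ are called *blocks*. Put $T=F^L$. A *mixture* of $p=(x,y)$ is any sequence that agrees on each block with the itinerary of $x$ or with that of $y$. Say that site 0 is *free* for $p$ if both of the following hold.

**(F1)** There is a pair in $R_0\times R_0$ having the same unordered pair of words as $p$ on each of the blocks $[-L,0)$ and $[0,L)$.

**(F2)** No mixture of $p$ has a bad word on an interval $[i,j)$ with $i\le0\le j$ and $j-i\ge L$.

Site $j$ is free for $p$ if site 0 is free for $T^jp$. Because (F2) involves *all* mixtures, the set of free sites depends only on the unordered pairs of blocks.

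If $j$ is free, Proposition 7.4 gives a unique pair $s_jp$ whose itineraries are those of $p$, exchanged from time $jL$ on. It has the same free sites as $p$. Thus the maps $s_j$ at free sites are commuting involutions.

**Lemma 8.1.** *Let 0 be free for $(x,y)$, and let $s_0(x,y)=(x',y')$. At each time $i<0$, the orbits of $x',y'$ are within $\varrho$-distance $C\theta^{(N+|i|)/4}$ of those of $x,y$ respectively. At each time $i\ge0$, they are within that distance of those of $y,x$. The constant $C$ does not depend on $N$ or $L$.*

*Proof.* We treat $x'$ and $i<0$; the other cases are symmetric. The itineraries of $x$ and $x'$ agree on $(-\infty,N)$. Put $\ell=\lfloor(N+|i|)/2\rfloor$.

If $|i|\ge L/2$, apply (6.3) to $x$, which lies in $K_{L/40}$ by Proposition 7.4. If $|i|<L/2$, then $[i-\ell,i+\ell]\subset[-L,N)$. On that interval $x$ and $x'$ agree with a common point of $R_0\subset K_{M_1}$. Apply (6.3) to that point. ∎

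Put $\lambda=\theta^{\alpha/4}$. For a possibly complex Hölder function $\psi$, let $\Psi(x,y)=\psi(x)+\psi(y)$. Since $\Psi$ is symmetric, Lemma 8.1 gives
$$|\Psi(F^is_jp)-\Psi(F^ip)|\le C\|\psi\|_\alpha\lambda^{N+|i-jL|}\qquad\text{for all }i\in\mathbb Z.\tag{8.1}$$
So for a finite product $\sigma$ of exchanges at free sites, we can define the cocycle
$$\Delta^\psi(\sigma,p)=\sum_{i\in\mathbb Z}\big(\Psi(F^i\sigma p)-\Psi(F^ip)\big).$$

**Lemma 8.2.** *If $L$ is large, there is $c>0$ such that at least $cn$ of the sites in $[0,n)$ are free, outside a set of exponentially small $\nu$-measure.*

*Proof.* For $|I|=\ell\ge L$, let $\tilde Q_I$ be the set of pairs that have a mixture which is bad on $I$. We claim that $\operatorname{cap}_I(\tilde Q_I,40)\le e^{-\gamma'\ell}$ for all large $L$, with $\gamma'>0$ independent of $L$.

The blocks cut $I$ into $r\le3\ell/L$ pieces. Let $e(x)$ be the total length of the prefixes and suffixes of these pieces for $x$. Summing Lemma 2.1 over the possible lengths shows that $\{e\ge\eta\ell\}$ has capacity at most $C^re^{-\gamma_0\eta\ell/2}$.

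Now consider pairs with $e(x),e(y)<\eta\ell$. Fix one of the $2^r$ assignments of the pieces to $x$ or $y$. Fix also a member $A$ of an efficient cover of $Q_\ell$, translated to $I$. Suppose the resulting mixture agrees on $I$ with some $z\in A$.

On each piece, the assigned orbit is within $d$-distance 1 of $z$. By (C2), the sum of $\varphi$ along the assigned pieces is at most
$$\log w_I(A)+rV+4\eta\ell\|\varphi\|_\infty.$$
Cover the unassigned orbit on each piece using Lemma 2.1, at a total cost of $C^r$. The resulting sets have diameter less than 37. Altogether,
$$\operatorname{cap}_I(\tilde Q_I,40)\le C^r\big(e^{-\gamma_0\eta\ell/2}+e^{-(\gamma-4\eta\|\varphi\|_\infty)\ell}\big).$$
Taking $\eta$ small and then $L$ large proves the claim.

Condition (F1) defines a finite union of cylinders of measure at least $c_0=\mu(R_0)^2$, a number independent of $L$. By Lemma 5.1, outside an exponentially small set it holds at $c_0n/2$ or more of the sites.

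If site $j$ fails (F2), then at least $L/2$ times in $[jL-L/2,jL+L/2)$ are covered by the family $\tilde Q_I$. Apply Lemma 5.2 with density $c_0/10$, taking $L\ge N_0$. Outside an exponentially small set, at most $c_0n/5+1$ sites fail (F2). ∎

### The Jacobian of an exchange

**Lemma 8.3.** *For every bounded Borel function $G$,*
$$\int_{\{j\text{ free}\}}G\,d\nu=\int_{\{j\text{ free}\}}G(s_jp)\,e^{\Delta^\varphi(s_j,p)}\,d\nu(p).$$

*Proof.* This is a variational argument of Lanford–Ruelle type. We may take $j=0$.

*Coordinates.* Let $Y_i$ be the unordered pair of words on block $i$. Let $o_i=\pm1$ record their lexicographic order, using an independent fair coin when they are equal. Put $\zeta_i=o_{i-1}o_i$. Then $(Y,\zeta)$ determines the unordered pair $\{x,y\}$ almost surely, $Y$ determines the free sites, and $s_i$ flips only $\zeta_i$.

We may flip $\zeta$ at any set of free sites, even an infinite one, and still obtain a pair of points. Indeed, for a fixed free site $i$, all finite modifications have both coordinates in $f^{-iL}K_{L/40}$. On this compact set the itinerary map is a homeomorphism, so we can pass to the limit. The bounds (8.1) add up in this limit.

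*Maximality.* Let $m$ be a power of 2. Let $\zeta'$ be a random modification of $\zeta$ at free sites, jointly stationary with $(Y,\zeta)$ under the shift by $m$. Define its *free energy* to be the entropy of $(Y,\zeta')$ per $m$ blocks, plus the expectation of $S_{[-mL/2,mL/2)}\Phi$ at the modified pair.

Ordering that pair by a fair coin gives a $T^m$-invariant measure on $X^2$. The entropy of $(Y,\zeta')$ exceeds the entropy of this measure by at most
$$m\log2\cdot\mathbb P(\text{the two words on block 0 are equal}),$$
with equality for $\zeta'=\zeta$. Since $\nu$ is an equilibrium state, $\zeta$ maximizes the free energy.

*Comparison.* Let $\zeta^\circ$ be $\zeta$ with its values at the free sites in $m\mathbb Z$ reset to $+1$. Put $\mathcal F_m=\sigma(Y,\zeta^\circ)$. When 0 is free, let $\Delta_m$ be $\Delta^\varphi(s_0,\cdot)$ evaluated at $(Y,\zeta^\circ)$.

Define $\zeta'$ by flipping these sites of $\zeta^\circ$ independently given $\mathcal F_m$. Site 0 is flipped with probability $e^{\Delta_m}/(1+e^{\Delta_m})$, and the other sites follow the translated rule.

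Let $\zeta''$ be either $\zeta$ or $\zeta'$. By (8.1), its expected energy exceeds that of $\zeta^\circ$ by
$$\mathbb E\big[1_{\{0\text{ free},\,\zeta''_0=-1\}}\Delta_m\big]+o(1)\qquad(m\to\infty).$$
Its entropy exceeds that of $\zeta^\circ$ by $H(\zeta''_0\mid\mathcal F_m,\zeta''_{-m},\zeta''_{-2m},\dots)$. This is at most $H(\zeta''_0\mid\mathcal F_m)$, with equality for $\zeta'$. Maximality of $\zeta$ therefore gives
$$H(\zeta_0\mid\mathcal F_m)+\mathbb E\big[1_{\{0\text{ free},\,\zeta_0=-1\}}\Delta_m\big]\ge\mathbb E\big[1_{\{0\text{ free}\}}\log(1+e^{\Delta_m})\big]-o(1).$$

*The limit.* As $m\to\infty$, the $\mathcal F_m$ increase to a $\sigma$-algebra $\mathcal F$. On $\{0\text{ free}\}$ it is generated by $Y$ and $(\zeta_i)_{i\ne0}$. By (8.1), $\Delta_m$ converges uniformly to the energy change $\Delta$ caused by flipping $\zeta_0$ from $+1$ to $-1$, with the other signs as in $\zeta$.

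For every $r\in[0,1]$,
$$-r\log r-(1-r)\log(1-r)+r\Delta\le\log(1+e^\Delta),$$
with equality only at $r=e^\Delta/(1+e^\Delta)$. So the limiting inequality forces
$$\mathbb P(\zeta_0=-1\mid\mathcal F)=e^\Delta\,\mathbb P(\zeta_0=+1\mid\mathcal F)\qquad\text{on }\{0\text{ free}\}.$$
Finally, $s_0$ preserves $o_{-1}$. By symmetry of $\nu$, this is a fair sign independent of $(Y,\zeta)$. The formula follows. ∎

### Cancellation

Write $\partial_i$ for the difference operator in coordinate $i$ on $\{0,1\}^r$, and $|\sigma|=\sum_i\sigma_i$.

**Lemma 8.4.** *Let $\eta=1/100$. Suppose $U:\{0,1\}^r\to\mathbb C$ satisfies $U(0)=0$, $|\partial_iU|\le\eta$, and $|\partial_i\partial_jU|\le\eta^{1+|i-j|}$ for $i\ne j$. Then*
$$\Big|2^{-r}\sum_\sigma(-1)^{|\sigma|}e^{U(\sigma)}\Big|\le2^{-r}.$$

*Proof.* Telescoping twice gives $U=\sum_JU_J$, summed over the intervals $J\subset\{1,\dots,r\}$. Here $U_{\{i\}}=\sigma_i\partial_iU(0)$. For $j<i$, the term $U_{[j,i]}$ is $\sigma_j\sigma_i\,\partial_j\partial_iU$, evaluated with the coordinates outside $[j,i]$ set to 0. So $U_J$ depends only on the coordinates in $J$, and $|U_J|\le\eta^{|J|}$.

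Expand $e^U=\prod_J\big(1+(e^{U_J}-1)\big)$. A term has zero average against $(-1)^{|\sigma|}$ unless its intervals cover $\{1,\dots,r\}$. In that case their lengths sum to at least $r$. Hence the average has modulus at most
$$4^{-r}\prod_J\big(1+2(4\eta)^{|J|}\big)\le4^{-r}e^{r/12}\le2^{-r}.\qquad∎$$

**Proposition 8.5.** *Let $a_1,a_2,b_1,b_2,\psi$ have Hölder norm at most 1, and put*
$$Z_{kl}=\int a_k\;e^{tS_{[1,n)}\psi}\;b_l\circ f^n\,d\mu.$$
*There are uniform constants $C$, $t_0>0$ and $\kappa<1$ such that $|Z_{11}Z_{22}-Z_{12}Z_{21}|\le C\kappa^n$ for all complex $|t|\le t_0$.*

*Proof.* Define
$$A(x,y)=a_1(x)a_2(y)-a_2(x)a_1(y).$$
Define $B$ in the same way from $b_1\circ f^n$ and $b_2\circ f^n$, and put $\Sigma=S_{[1,n)}\Psi$. The determinant equals $\frac12\int ABe^{t\Sigma}\,d\nu$.

Let $\Omega_J$ be the set of pairs for which the set of free sites $j$ with $jL\in[n/3,2n/3]$ is exactly $J$. By Lemma 8.2, the sets $\Omega_J$ with $|J|<cn$ contribute $O(e^{-cn+2|t|n})$ in total.

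Now let $r=|J|\ge cn$. The exchanges at the sites of $J$ give an action of $\{0,1\}^r$ on $\Omega_J$. By Lemma 8.3 and the cocycle identity,
$$\int_{\Omega_J}ABe^{t\Sigma}\,d\nu=\int_{\Omega_J}2^{-r}\sum_\sigma(ABe^{t\Sigma})(\sigma p)\,e^{\Delta^\varphi(\sigma,p)}\,d\nu(p).$$
By Lemma 8.1 and (8.1), up to errors $O(\lambda^{n/3})$,
$$A(\sigma p)=A(p),\qquad B(\sigma p)=(-1)^{|\sigma|}B(p),\qquad\Sigma(\sigma p)=\Sigma(p)+\Delta^\psi(\sigma,p).$$
Since $\int_{\Omega_J}e^{\Delta^\varphi(\sigma,p)}d\nu=\nu(\Omega_J)$, these errors contribute $O(\lambda^{n/3}e^{2|t|n})\,\nu(\Omega_J)$. The main term is
$$\int_{\Omega_J}ABe^{t\Sigma}\cdot2^{-r}\sum_\sigma(-1)^{|\sigma|}e^{U(\sigma)}\,d\nu,\qquad U(\sigma)=\Delta^{\varphi+t\psi}(\sigma,p).$$

List the sites of $J$ in increasing order. For $|t|\le1$, (8.1) gives $|\partial_iU|\le C\lambda^N$. To bound a second difference, use at each time the bound (8.1) for the more distant of the two sites. This gives
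$$|\partial_i\partial_jU|\le C\lambda^{N+L|i-j|/2}.$$
These constants do not depend on $N$ or $L$, and $L\ge2N$. So Lemma 8.4 applies if $N$ was chosen large enough. The main term is then $O(2^{-cn}e^{2|t|n})\,\nu(\Omega_J)$.

Sum over $J$ and take $t_0$ small. ∎

### Proof of Theorem B

**(1)** Take $t=0$ and $a_2=b_2=1$ in Proposition 8.5.

**(2)** Let $Z_n(t)=\int e^{tS_n\psi}d\mu$. Take $a_1=b_1=e^{t\psi}$ and $a_2=b_2=1$, rescaling to meet the norm bound. This gives
$$|Z_{n+1}Z_{n-1}-Z_n^2|\le C\kappa^n.$$
Put $r_n=Z_n/Z_{n-1}$. Fix $\beta\in(\sqrt\kappa,1)$ and $n_0$ with $\sum_{n\ge n_0}C(\kappa/\beta^2)^n<(1-\beta)/2$. Shrink $t_0$ so that $|r_n-1|<(1-\beta)/2$ for $n\le n_0$.

By induction, for all $n\ge n_0$,
$$|r_n-1|<1-\beta,\qquad|Z_n|\ge\beta^n,\qquad|r_{n+1}-r_n|=\frac{|Z_{n+1}Z_{n-1}-Z_n^2|}{|Z_nZ_{n-1}|}\le C(\kappa/\beta^2)^n.$$
Thus $\log r_n$ converges uniformly and exponentially fast to a holomorphic function $p$. The expansion follows, with $c=\sum_{n\ge1}(\log r_n-p)$ and a larger $\kappa$.

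For small real $t$, the potential $\varphi+t\psi$ also satisfies (C1)–(C4). Indeed, the two gaps persist under small uniform perturbations, and (H) gives (C2). Write $P_t=P(\varphi+t\psi)$.

Take the cover from Lemma 2.1 for this potential. Cut each member into $O(n)$ pieces on which $S_n\psi$ varies by at most 1. Then (4.3) gives $Z_n\le Cne^{nP_t}$.

Next take the separated good segments from Lemma 4.1 for this potential. Their closed Bowen balls of radius 8 are disjoint, so (4.1) and (H) give $Z_n\ge ce^{nP_t}$. Hence $p(t)=P_t$.

**(3)** Differentiating (2) at 0 gives $p'(0)=\int\psi\,d\mu$. Taking $t=is/\sqrt n$ in (2) gives the central limit theorem. The rate follows from (2) and Esseen's smoothing inequality; this is Hwang's quasi-powers theorem [Hw].

**(4)** For small real $t$ of either sign, the variational principle and (2) give
$$t\Big(\int\psi\,dm-\int\psi\,d\mu\Big)\le P(\varphi)-h(m)-\int\varphi\,dm+Ct^2.$$
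Optimize over $t$. When the pressure deficit is bounded below, the claim is trivial. ∎

## 9. Proof of Corollary D

**Part 1.** For a continuous map, pass to the natural extension. Let $d$ be the distance between zeroth coordinates, and let $\varrho$ be the normalized metric $\sum_{k\ge0}2^{-k}\operatorname{dist}(x_{-k},y_{-k})$.

Decompositions and the pressure gap lift. Almost positive expansivity gives almost expansivity. Specification lifts too: prepend more and more good segments and take a limit, to obtain a gluing point that has a backward orbit.

Thus the hypotheses of [CT14, Theorem B], with specification scale $\delta$, give (C1)–(C4) for $\varphi=0$ and $\varepsilon=7\delta$. By [CT14, Proposition 3.13], $\liminf_n\mu(A\cap f^{-n}B)>0$ for all sets $A,B$ of positive measure. So $q=1$, and Theorem A applies.

Nontrivial positively expansive factors of $\beta$-shifts satisfy these hypotheses at all small scales [CT14, §4]. In Reddy's expanding metric [Re] they satisfy (H). This lifts to the natural extension with $\theta$ replaced by $\max(\theta,2/3)$.

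**Part 2.** Let every segment be good, and take $\varepsilon=100\delta$ small. Lengthening each segment by one step turns gaps of length $\tau$ into gaps of length $\tau+1$. So $q=1$.

For the subshifts in Parts 3 and 4, take $d(x,y)=1_{\{x_0\ne y_0\}}$, $\delta=1/200$, $\varepsilon=1/2$, and the usual metric $\varrho$. Then (C4) and (H) are automatic, and so is (C2) for Hölder potentials.

**Part 3.** Let $\mathcal P=\mathcal S$ consist of the concatenations of fourth powers. Let $\mathcal G$ consist of the words that neither begin nor end with a fourth power. By [Cl25, Theorem 2.1 and Lemma 2.2], this is a decomposition satisfying (C1) and (C3), and any four good words can be glued with one fixed gap $g$. It remains to prove $q=1$.

Let $k\ge2$ be the size of the alphabet, and let $c_n$ count the words of length $n$ containing no twelfth power. We use a counting argument of Rosenfeld's type. A word ending in $v^{12}$ is determined by $|v|$ and by what remains after deleting its last $11|v|$ letters. Therefore
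$$c_{n+1}\ge kc_n-\sum_{\ell\ge1}c_{n+1-11\ell},$$
and by induction $c_{n+1}\ge0.9k\,c_n$. The entropy of a subshift equals the growth rate of the words avoiding its forbidden list. Hence $h\ge\log(0.9k)>\frac34\log k$.

Let $E$ be the set of sequences in which no fourth power starts at position 0 or at position 1. Suppose $\mu(E)=0$. Then almost every future is an infinite concatenation of words $v^4$ and $av^4$, with $a$ a letter.

The length generating function of these words, evaluated at $k^{-3/4}$, is at most
$$\frac{1+k^{1/4}}{k^2-1}<1.$$
So there are $O(k^{3n/4})$ such concatenations of length $n$. By (4.3), each has measure at most $Ce^{-nh}$. By Borel–Cantelli, almost every future has only finitely many of them as prefixes, a contradiction. Thus $\mu(E)>0$.

Choose a compact set $E^+\subset E$ of positive measure, consisting of points generic for one component $(f^q,\mu_j)$. In Lemma 4.3, both $E^+$ and $fE^+$ have $b=0$. Applying (4.2) to both, with the same $E^-$ and $g$, gives $j\equiv j+1\pmod q$. Hence $q=1$.

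**Part 4.** Let $\mathcal G$ consist of the concatenations of generators, and let $\mathcal P=\mathcal S$ consist of the subwords of generators. Condition (C3) is the hypothesis. Since the generator lengths have gcd 1, every sufficiently large gap can be filled with generators. This gives (C1) and $q=1$. ∎
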